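\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\sfA}{\mathsf{A}}
\newcommand{\sfV}{\mathsf{V}}
\newcommand{\sfj}{\mathsf{j}}
\newcommand{\sfm}{\mathsf{m}}
\newcommand{\bfL}{\mathbf{L}}
\newcommand{\bfR}{\mathbf{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\E}{\varepsilon}
\newcommand{\sn}[1]{[\![#1]\!]}
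\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title[Exclusion processes with several conservation laws]
{Exclusion Processes with Several Conservation Laws and Kardar--Parisi--Zhang Universality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider exclusion processes on $\bbZ$ with finitely many species and lanes, finite-range configuration-dependent rates, and an invariant product measure. Assuming that the characteristic velocities are distinct, we determine the dynamical exponent of every normal mode \emph{at fixed asymmetry}. A mode with non-zero self-coupling, which is the generic case, has the Kardar--Parisi--Zhang (\textsc{kpz}) exponent: its height has variance $t^{2/3+o(1)}$, however it is coupled to the other modes. The remaining modes have the exponents predicted by nonlinear fluctuating hydrodynamics, including the exponent $5/3$ of a mode driven by a \textsc{kpz} mode. In the generic case, once the asymmetry is weakened by an arbitrarily small power of time, the two-time law of each mode converges to that of the \textsc{kpz} fixed point. No solvability or attractiveness of the particle system is assumed. The main tool is a smoothing estimate for the stochastic Burgers equation.
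\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper concerns the long-time fluctuations of finite-range exclusion processes with several conserved quantities. Fix finite sets $E_1,\dots,E_J$. A configuration $\eta$ assigns to the site $x\in\bbZ$ of lane $j$ a species $\eta^j(x)\in E_j$, a hole being one of the species. Let $\eta^{j;x,y}$ be obtained from $\eta$ by exchanging $\eta^j(x)$ and $\eta^j(y)$, and let $\tau_x$ be the shift. Given a hopping range $m$ and local functions $c_{j,l}\ge0$, the generator is
\begin{equation}\label{eq:L}
Lf(\eta)=\sum_{x}\sum_{j=1}^J\sum_{l=1}^m c_{j,l}(\tau_x\eta)\big(f(\eta^{j;x,x+l})-f(\eta)\big).
\end{equation}
We assume that $c_{j,1}(\eta)+c_{j,1}(\eta^{j;0,1})>0$ whenever $\eta^j(0)\neq\eta^j(1)$. We also assume that there is a translation invariant, invariant measure $\nu$ under which the $\eta^j(x)$ are independent with full support. The process always starts from $\nu$. Examples are the non-simple exclusion processes of Dembo and Tsai \cite{DT}, the three-species model of \cite{CGMO}, and the interacting multi-lane processes of \cite{PSSS}.

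There are $d=\sum_j(|E_j|-1)$ conserved quantities. Let $\xi^1,\dots,\xi^d$ be a basis, orthonormal in $L^2(\nu)$, of the centered functions of the form $\sum_j\xi_j(\eta^j(0))$, and put $\xi^\alpha_t(x)=\xi^\alpha(\tau_x\eta_t)$. For small $u\in\bbR^d$ let $\nu_u$ be the product measure under which $\xi^\alpha$ has mean $u_\alpha$. The flux is
\[
\sfj^\alpha(u)=\sum_{j,l}l\,\bbE_{\nu_u}\big[c_{j,l}(\eta)\big(\xi^\alpha(\eta)-\xi^\alpha(\eta^{j;0,l})\big)\big].
\]
Its Jacobian at $0$ is symmetric \cite{GS,TV}, so we can choose the basis such that
\begin{equation}\label{eq:flux}
\sfj^\alpha(u)=\sfj^\alpha(0)+v_\alpha u_\alpha+\sum_{\beta,\gamma}G^\alpha_{\beta\gamma}u_\beta u_\gamma+O(|u|^3),
\qquad G^\alpha_{\beta\gamma}=G^\alpha_{\gamma\beta}.
\end{equation}
The $\xi^\alpha$ are then the \emph{normal modes}. Our last assumption is strict hyperbolicity:
\begin{equation}\label{eq:hyp}
v_1,\dots,v_d\ \text{ are distinct.}
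\end{equation}

Each mode has its own growth model. Let $h^\alpha_t(0)$ be the net amount of $\xi^\alpha$ carried leftward across the bond $(0,1)$ during $[0,t]$, and extend it to $x\in\bbZ$ by $h^\alpha_t(x)-h^\alpha_t(x-1)=\xi^\alpha_t(x)$. The structure function of the mode, in its moving frame, is
\[
\widehat S_\alpha(k,t)=\sum_x e^{ik(x-v_\alpha t)}\,\bbE\big[\xi^\alpha_t(x)\xi^\alpha_0(0)\big].
\]

For $d=1$ a good deal is known about Kardar--Parisi--Zhang (\textsc{kpz}) universality. With asymmetry $\E^{1/2}$ at the length scale $\E^{-1}$, convergence to the \textsc{kpz} equation was proved for simple exclusion in \cite{BG}, for a class of non-solvable processes with $m\le3$ in \cite{DT}, and for wider classes in \cite{GoJ,GP18,Y20,Y24}. At fixed asymmetry the height of simple exclusion has variance of order $t^{2/3}$ \cite{BS}, and finite-range processes have been studied by comparison with it \cite{QS,QV}.

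For $d\ge2$ the modes drive one another, and there is in general no solvable process with the same flux to compare with. Nonlinear fluctuating hydrodynamics \cite{vB,FSS,Sp,SpSt} predicts that a mode which is \emph{self-coupled}, meaning $G^\alpha_{\alpha\alpha}\neq0$, has the \textsc{kpz} exponent nevertheless. This prediction underlies the appearance of \textsc{kpz} scaling in one-dimensional fluids and chains. Popkov, Schadschneider, Schmidt and Sch\"utz \cite{PSSS} extended it to all modes. Using a mode-coupling approximation they arrived at the dynamical exponents
\begin{equation}\label{eq:z}
z_\alpha=\begin{cases}
3/2,&\text{if } G^\alpha_{\alpha\alpha}\ne0,\\
2,&\text{if } G^\alpha_{\beta\beta}=0\text{ for all }\beta,\\
\min\{1+1/z_\beta: G^\alpha_{\beta\beta}\neq0\},&\text{otherwise.}
\end{cases}
\end{equation}
The right side is a contraction of $[3/2,2]^d$, so \eqref{eq:z} has exactly one solution there. Our main result proves this prediction.

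\begin{theorem}\label{thm:main}
Consider a process \eqref{eq:L} satisfying the assumptions above. For every mode $\alpha$,
\begin{equation}\label{eq:var}
\Var h^\alpha_t(\lfloor v_\alpha t\rfloor)=t^{1/z_\alpha+o(1)}\qquad\text{as }t\to\infty .
\end{equation}
In particular the variance is $t^{2/3+o(1)}$ for every self-coupled mode. Moreover, for any $\E\in(0,1)$, with $T_\pm=|k|^{-z_\alpha\mp\E}$,
\begin{equation}\label{eq:relax}
\lim_{k\to0}\ \sup_{t\le T_-}|\widehat S_\alpha(k,t)-1|=0,
\qquad
\lim_{k\to0}\frac1{T_+}\int_0^{T_+}|\widehat S_\alpha(k,t)|^2dt=0 .
\end{equation}
\end{theorem}

The rates in Theorem \ref{thm:main} are fixed, and no gradient condition, smallness, or symmetry of the tensor $G$ is imposed. The possible values of $z_\alpha$ are the ratios $2,\frac32,\frac53,\frac85,\dots$ of consecutive Fibonacci numbers, and the golden mean. We show in Appendix \ref{sec:app} that all of them occur with one lane and $m=3$. Some correction to a pure power is expected in general, since a cubic term in the flux should give a logarithm when $z_\alpha=2$.

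Earlier rigorous results on coupled modes are of three kinds. Under the weak asymmetry of \cite{BG,DT}, stochastic Burgers equations were derived for a three-species model in \cite{CGMO}; see also \cite{DS}. Exact computations give Tracy--Widom asymptotics for an integrable two-species process \cite{Chen}, and the exponent $3/2$ for the energy of harmonic chains with noise \cite{BGJ,JKO}. For non-solvable nonlinear systems, the resolvent method of \cite{LQSY} proves superdiffusivity, with upper and lower exponents that do not match \cite{BGo}. We know of no earlier determination of the \textsc{kpz} exponent for a non-solvable system of mutually coupled modes at fixed asymmetry.

The Cole--Hopf transformation used in \cite{BG,DT} does not linearize a system of coupled modes, so our starting point is the resolvent. As in \cite{LQSY,Yau}, we expand it in polynomials of the modes. The quadratic part of the flux then splits one Fourier mode into two, or merges two into one. When different modes take part, \eqref{eq:hyp} makes most such transitions oscillate, and this gains a power of the wave number. A self-coupling does not oscillate. It acts on all scales at once, and truncations at bounded degree have not produced the exponent $3/2$ even for $d=1$.

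We treat self-couplings by means of the stochastic Burgers equation itself. Its two-point function is not enough, because the other modes act on arbitrary observables. We prove that \emph{every} observable, outside a very rare set of configurations, loses its dependence on the length scale $\ell$ in time $\ell^{3/2}$, up to logarithms. The reason is geometric. A piece of the interface that lies in a valley is forgotten, with positive probability, by the forward dynamics. A piece that does not is forgotten by the time-reversed dynamics, and the real part of the resolvent does not distinguish the two.

The same estimates identify the limit if the asymmetry is weakened by an arbitrarily small power. Let $\mathcal S$ be the generator \eqref{eq:L} with $m=1$ and $c_{j,1}\equiv1$. Adding a multiple of $\mathcal S$ to $L$ changes neither $\nu$ nor the flux. Let $\mathfrak h$ be the \textsc{kpz} fixed point \cite{MQR} started from a two-sided Brownian motion of diffusivity $2$.

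\begin{theorem}\label{thm:fp}
Assume in addition that all modes are self-coupled, and fix $0<\varkappa<\frac13$. For the process with generator $L+t^\varkappa\mathcal S$ put
\[
\calY^t_T(\varphi)=t^{-1/3}\sum_x\varphi\big(t^{-2/3}(x-v_\alpha tT)\big)\,\xi^\alpha_{tT}(x),\qquad\varphi\in C_c^\infty(\bbR).
\]
Then for every $\alpha$ and $T>0$, as $t\to\infty$, the pair $(\calY^t_0,\calY^t_T)$ converges in finite-dimensional distributions to $(\calY_0,\calY_T)$, where
\[
\calY_T=-2^{-1/2}\sign(G^\alpha_{\alpha\alpha})\,\partial_X\mathfrak h\big(2\sqrt2\,|G^\alpha_{\alpha\alpha}|\,T,\cdot\big).
\]
\end{theorem}

The weak asymmetry of \cite{BG,CGMO,DT} corresponds to $\varkappa=\frac13$, and fixed asymmetry to $\varkappa=0$. Theorem \ref{thm:fp} proves the decoupling predicted in \cite{FSS,Sp} on the whole range in between. At $\varkappa=0$ we obtain the exponents but not the limit law.

Theorem \ref{thm:main} follows from a spectral estimate on the ring $\bbZ_N$. Put $\mu=N^{-1/2}$ and $c_0=\frac12\min_{\alpha\ne\beta}|v_\alpha-v_\beta|$ (with $c_0=1$ if $d=1$). Throughout, $A\lesssim B$ means $A\le N^{o(1)}B$, uniformly in all parameters that have not been fixed. For $k\in\frac{2\pi}N\bbZ$ let $\phi^\alpha_k=N^{-1/2}\sum_xe^{ikx}\xi^\alpha(x)$, and define the probability measure $\sfm_k$ by
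\[
e^{-iv_\alpha kt}\langle\phi^\alpha_k,e^{tL}\phi^\alpha_k\rangle=\int e^{iwt}\,\sfm_k(dw).
\]

\begin{proposition}\label{prop:spec}
For $\mu^{1/2}\le|k|\le1$, $|w|\le c_0|k|$ and $\mu\le\lambda\le1$,
\begin{equation}\label{eq:spec}
\sfm_k([w-\mu,w+\mu])\lesssim\frac{\mu\,|k|^{z_\alpha}}{|k|^{2z_\alpha}+w^2},
\qquad
\int\frac{u^2}{\lambda^2+u^2}\,\sfm_k(du)\lesssim k^2\lambda^{-3/2}.
\end{equation}
\end{proposition}

In Section \ref{sec:fock} we bound the resolvent of $L$ by a variational problem that depends only on $v$ and $G$. In Section \ref{sec:exp} we estimate this problem and prove Proposition \ref{prop:spec} and Theorem \ref{thm:main}. The input on self-couplings is Lemma \ref{lem:kpz}, which is proved in Section \ref{sec:smooth}. Theorem \ref{thm:fp} is proved in Section \ref{sec:exact}.

\section{Mode-coupling hierarchy}\label{sec:fock}

Let $\calP=\{p\in\frac{2\pi}N\bbZ:0<|p|\le1\}$ and write $\int dp=N^{-1}\sum_p$. A \emph{quantum} is a pair $(\alpha,p)$ of a mode and a momentum $p\in\calP$. A \emph{state} is a finite list $((\alpha_i,p_i))_{i\le n}$ of quanta, and a \emph{kernel} of degree $n$ is a function of such lists. The Fock space $\calF$ is the direct sum over $n$ of the $L^2$ spaces of symmetric kernels. We write $e_{\alpha,p}$ for the unit vector of one quantum, and $a^*_{\alpha,p}$, $a_{\alpha,p}$ for the operators that create and annihilate it.

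For a function $\Phi\ge0$ of the state put $\av{\Phi}_Y=\int\Phi|Y|^2$, where the integral includes the sums over modes and degrees. A non-symmetric kernel stands for its symmetrization; symmetrizing does not increase $\av\Phi_Y$ if $\Phi$ is symmetric. Given a bounded real $\omega$, put
\[
\sigma_0=\sum_ip_i^2,\qquad\sigma=\mu+\sigma_0,\qquad\Omega=\sum_iv_{\alpha_i}p_i-\omega,\qquad\|Y\|_{\pm1}^2=\av{\sigma^{\pm1}}_Y .
\]
A kernel is \emph{admissible} if its degree is at most $(\log N)^C$ for an arbitrary fixed $C$. The letter $C$ denotes constants that may change between occurrences.

The \emph{splitting} $\alpha\to\beta\gamma$ and its adjoint, the \emph{merging} $\beta\gamma\to\alpha$, are
\begin{align*}
(\mathsf S^\alpha_{\beta\gamma}Y)((\beta,p),(\gamma,p'),\cdot)&=(p+p')\,Y((\alpha,p+p'),\cdot),\\
(\mathsf M^\alpha_{\beta\gamma}Y)((\alpha,P),\cdot)&=P\int Y((\beta,p),(\gamma,P-p),\cdot)\,dp .
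\end{align*}
We call both \emph{vertices}. The three quanta involved are the \emph{legs}, and their momenta are restricted to $\calP$. On symmetric kernels of degree $n$ define
\begin{equation}\label{eq:A}
A=i\sum_{\alpha,\beta,\gamma}G^\alpha_{\beta\gamma}\big(n\sqrt{n+1}\,\mathsf S^\alpha_{\beta\gamma}+(n-1)\sqrt n\,\mathsf M^\alpha_{\beta\gamma}\big).
\end{equation}
This operator is antisymmetric and conserves the total momentum. With $n_*=\exp\sqrt{\log N}$, define the seminorm
\begin{equation}\label{eq:sn}
\sn Y=\inf\big\{\|X\|_1+\|Y-(i\Omega+A)X\|_{-1}:\ \deg X\le n_*\big\}.
\end{equation}
Note that every fixed power of $n_*$ is $\lesssim1$.

We now relate kernels to functions on the ring. Choose an orthonormal basis $\zeta^1,\dots,\zeta^d$ of the span of the $\xi^\alpha$ in which each element depends on one lane only. Call $((b_i,x_i))_{i\le n}$ \emph{allowed} if no two entries refer to the same site of the same lane. The corresponding monomials $\prod_i\zeta^{b_i}(x_i)$ form an orthonormal basis of $L^2(\nu)$. Invariance of $\nu$ on $\bbZ$ says that, in the expansion of $\sum_{j,l}(c_{j,l}(\eta^{j;0,l})-c_{j,l}(\eta))$, the coefficients of the translates of each monomial sum to zero. Hence $\nu$ is invariant on all large rings.

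In this section kernels may have any momenta in $\frac{2\pi}N\bbZ\cap(-\pi,\pi]$, while the legs of $A$ remain in $\calP$. We express a kernel in the basis $\zeta$ by an orthogonal change of labels, and in position variables by $F(\mathbf x)=\int e^{i\mathbf p\cdot\mathbf x}F(\mathbf p)d\mathbf p$. For symmetric $F$ of degree $n$ put
\[
IF=(n!)^{-1/2}\sum_{\text{allowed}}F((b_1,x_1),\dots,(b_n,x_n))\prod_i\zeta^{b_i}(x_i).
\]
In particular $Ie_{\alpha,k}=\phi^\alpha_k$. Let $\calD(f)=-\langle f,\mathcal Sf\rangle$ and $\|f\|_1^2=\mu\|f\|^2+\calD(f)$. Exchanges preserve the degree. The symmetric and antisymmetric parts $L^s$, $L^a$ of $L$ have the form \eqref{eq:L} with coefficients $\frac12(c_{j,l}(\eta)\pm c_{j,l}(\eta^{j;0,l}))$. Thus $-\langle f,L^sf\rangle$ is comparable to $\calD(f)$.

The next lemma removes the exclusion constraint, in the spirit of \cite{LQSY}. It is proved in Appendix \ref{sec:app}.

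\begin{lemma}\label{lem:ext}
For $F$ of degree $n$ we have $\|IF\|\le\|F\|$ and $\calD(IF)\le C\av{\sigma_0}_F$. Conversely, there is a linear map $f\mapsto F$, commuting with translations, such that for $f$ of degree $n$ we have $IF=f$, $\|F\|\le C\|f\|$ and $\av{\sigma_0}_F\le Cn^C\calD(f)$.
\end{lemma}

\begin{lemma}\label{lem:comp}
Let $F,X$ have degree at most $2n_*$ and total momentum $k\in[-1,1]$ modulo $2\pi$, and let $|\omega|\le C|k|$. Then
\begin{equation}\label{eq:comp}
\big|\langle IF,(L^a-i\omega)IX\rangle-\langle F,(i\Omega+A)X\rangle\big|\lesssim\|F\|_1\|X\|_1 .
\end{equation}
This remains true if $\mu$ is replaced by $1/N$ in the norms.
\end{lemma}

\begin{proof}
After a decomposition into $N^{o(1)}$ pieces, we may assume that $F$ and $X$ are homogeneous of unit norm, with $\sigma^{1/2}\asymp q_F$ and $\sigma^{1/2}\asymp q_X$ on their supports. We must bound the left side by $q_Fq_X$. By antisymmetry we may assume that either $\deg F>\deg X$, or $\deg F=\deg X$ and $q_X\le q_F$. Put $n=\deg X$.

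Write $L^a=\sum_xL_x$, where $L_x$ involves only the sites in a window $[x-R,x+R]$. A \emph{contact} is a pair of variables at distance at most $2R+2$. If all momenta of a kernel $H$ are $O(q)$, with $q\ge1/N$, then $\sup_{x_i}|H|^2\le Cq\sum_{x_i}|H|^2$. Therefore
\begin{equation}\label{eq:contact}
\|\one_{\text{a contact}}H\|\lesssim q^{1/2}\|H\|,\qquad\|\one_{\text{two contacts}}H\|\lesssim q\|H\|.
\end{equation}
The terms containing $\omega$ thus differ by $\lesssim|\omega|(q_Fq_X)^{1/2}$. This suffices, because $|k|\lesssim q_F\wedge q_X$.

Let $\pi^r_x$ project onto the monomials with exactly $r$ factors in the window. We have to study $\sum_x\langle\pi_x^{r}IF,L_x\pi_x^{r'}IX\rangle$ for $r\ge r'\ge1$. We have $\sum_x\|L_x\pi_x^{r'}IX\|^2\lesssim q_X^2$. If $r'\ge2$, then \eqref{eq:contact} applied to the gradients of $X$ improves this to $q_X^3$. Hence the terms with $r\ge3$ are $\lesssim q_Fq_X$. The term $r=r'=2$ occurs only for equal degrees, and is $\lesssim q_F^{1/2}q_X^{3/2}\le q_Fq_X$.

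There remain $r'=1$ and $r\in\{1,2\}$. An exchange between $x$ and $x+l$, applied to $\sum_yX(y)\zeta^b(y)$, gives $(X(x+l)-X(x))(\zeta^b(x)-\zeta^b(x+l))$. Multiply the second factor by the coefficient of the exchange and expand in monomials. Our term becomes $n$ (if $r=1$) or $n\sqrt{n+1}$ (if $r=2$) times a finite linear combination of sums
\[
\sum_{x,\mathbf y}\overline{F(x+u_1,\dots,x+u_r,\mathbf y)}\,\big(X(x+u_0+1,\mathbf y)-X(x+u_0,\mathbf y)\big).
\]
Here the $u_i$ are bounded, and $\mathbf y$ is allowed and avoids the window. The mean of a monomial under a product measure is the product of the means. So, for given labels, the coefficients add up to the Taylor coefficient of order $r$ of the flux.

Dropping the constraints on $\mathbf y$ adds terms with one more contact. These are $\lesssim q_Fq_X$ if $r=2$, and $\lesssim q_F^{1/2}q_X^{3/2}$ if $r=1$. We may then translate $x$ so that $u_0=0$, and replace the other $u_i$ by $0$ at a cost $q_Fq_X$. In Fourier variables, by \eqref{eq:flux}, we have obtained the corresponding part of $\langle F,(i\Omega+A)X\rangle$, except that $iP$ is replaced by $e^{iP}-1$ and the legs are unrestricted.

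For $r=1$ the first discrepancy costs $q_X^2\le q_Fq_X$. For $r=2$, the terms with $|p|\vee|p'|>\frac12$ are $\lesssim q_X$ and force $q_F\ge c$. The terms with $pp'=0$ are $\lesssim N^{-1/2}q_X\le Cq_Fq_X$. In the remaining terms $|e^{iP}-1-iP|\le|P|(|p|+|p'|)$, which again costs $q_Fq_X$.
\end{proof}

\begin{proposition}\label{prop:transfer}
Let $|k|\le1$ and $|\omega|\le C|k|$. Suppose that $f$ has momentum $k$, that $\|f\|_1\le1$, and that $|\langle f,(L^a-i\omega)f'\rangle|\le\|f'\|_1$ for all $f'$. Let $F$ be given by Lemma \ref{lem:ext} in degrees up to $2n_*$. Then $|\langle F,Y\rangle|\lesssim\sn Y$ for admissible $Y$ of momentum $k$. Moreover, for $k\in\calP$,
\begin{equation}\label{eq:transfer}
\re\langle\phi^\alpha_k,(\mu+i\omega-L)^{-1}\phi^\alpha_k\rangle\lesssim\sn{e_{\alpha,k}}^2 .
\end{equation}
\end{proposition}

\begin{proof}
In \eqref{eq:sn} we may restrict to $X$ of momentum $k$. Lemmas \ref{lem:ext} and \ref{lem:comp} give $\|F\|_1\lesssim1$ and $|\langle F,(i\Omega+A)X\rangle|\lesssim\|X\|_1$, which proves the first claim.

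Let $\rho$ be the left side of \eqref{eq:transfer}. Put $f_1=(\mu+i\omega-L)^{-1}\phi_k^\alpha$ and $f_2=(\mu-i\omega-L^*)^{-1}\phi^\alpha_k$. Then $\|f_i\|_1^2\le C\rho$ and $(L^a-i\omega)(f_1+f_2)=(\mu-L^s)(f_1-f_2)$. The first claim, applied to a multiple of $f_1+f_2$, gives $2\rho=\langle f_1+f_2,\phi^\alpha_k\rangle\lesssim\rho^{1/2}\sn{e_{\alpha,k}}$.
\end{proof}

\section{Dynamical exponents}\label{sec:exp}

All kernels in this section are admissible. Put $\Gamma=\sigma+\sum_i|p_i|^{z_{\alpha_i}}$. Let $\sfA$ be the operator \eqref{eq:A} for a single mode with $G=1$; for that mode $z=3/2$. The following lemma is proved in Section \ref{sec:smooth}.

\begin{lemma}\label{lem:kpz}
Let $\mu\le g\le1$ and $0<k\le g^{2/3}$. On the admissible one-mode kernels $Z$ supported on $\{\sigma_0\ge k^2\}$ there is a linear map $Z\mapsto X$, with $X$ admissible, such that
\[
\|\sfA X-Z\|_{-1}^2+\av{g+\Gamma}_X\lesssim g^{1/3}k^{-2}\|Z\|^2 .
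\]
It conserves the total momentum and maps odd degrees to even degrees.
\end{lemma}

\subsection{Resolvent estimate}\label{sec:res}
Fix $0<a\le\frac1{20}$, and put $\delta=a^2/2$ and $\theta=\delta/4$. Note that $\frac a{1+a}\le a-\delta$. Let $s_\alpha=\frac32(1+a)$ if $\alpha$ is self-coupled and $s_\alpha=z_\alpha+a$ otherwise, and define
\[
D=\sigma+|\Omega|^{1+a}+\sum_i|p_i|^{s_{\alpha_i}} .
\]
Since $s_\alpha\le(1+a)z_\alpha$,
\begin{equation}\label{eq:DW}
D\le W^{1+a}\quad\text{implies}\quad|\Omega|\le W,\quad|p_i|^{z_{\alpha_i}}\le W,\quad\sigma\le W^{1+a}.
\end{equation}

\begin{proposition}\label{prop:res}
For all admissible $Y$ we have $\sn Y^2\lesssim\av{D^{-1}}_Y$.
\end{proposition}

We use only two properties of the seminorm: $\sn Y\le\|Y\|_{-1}$ and $\sn{(i\Omega+A)X}\le\|X\|_1$. The second gives
\begin{equation}\label{eq:nf}
\sn Y\le\|Y/\Omega\|_1+\sn{A(Y/\Omega)} .
\end{equation}
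Up to factors $N^{o(1)}$, we may estimate the vertices in $A$ one at a time. We consider only vertices with $G^\alpha_{\beta\gamma}\ne0$. Such a vertex is a \emph{self} vertex if $\alpha=\beta=\gamma$, \emph{diagonal} if $\alpha\ne\beta=\gamma$, and \emph{mixed} if $\beta\ne\gamma$. For a diagonal vertex, \eqref{eq:z} gives $z_\alpha\le1+1/z_\beta\le\frac53$.

For a vertex $\sfV$, let $\bar p$ and $\hat p$ be the largest moduli of the momenta of its incoming and of its outgoing legs, respectively. For a merging, the Cauchy--Schwarz inequality and $\int dp/|p|\lesssim1$ give
\begin{equation}\label{eq:cs}
|\sfV Y|^2\lesssim P^2\int\bar p\,|Y|^2dp .
\end{equation}
For a splitting, $\int\hat p^{-s}dp\le C\bar p^{1-s}$ when $s>1$. Hence for fixed $1<s\le2$,
\begin{equation}\label{eq:vertex}
\av{\hat p^{-s}}_{\sfV Y}\lesssim\av{\bar p^{3-s}}_Y,\qquad
\av{\hat p^{-s}}_{\sfV^qY}\lesssim q^{2-s}\av{\bar p}_Y .
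\end{equation}
Here $\sfV^q$ is the part of $\sfV$ in which some leg has momentum at most $q$ in modulus. The second bound follows as the first if the unpaired leg $P$ satisfies $|P|\le q$. Otherwise $p$ ranges over a set of measure $Cq$, and $q|P|^{2-s}\le Cq^{2-s}\bar p$.

Taking $s=2$ and using \eqref{eq:nf}, we get the crude bounds
\begin{equation}\label{eq:crude}
\sn{\sfV Y}^2\lesssim\av{\bar p}_Y,\qquad
\sn Y^2\lesssim\av{\min(\sigma^{-1},\sigma^{1/2}\Omega^{-2})}_Y\lesssim\av{D^{-1}+D^{-2}}_Y .
\end{equation}
Consequently the hypothesis
\begin{equation}\label{eq:H}
\sn Y^2\lesssim\Lambda\av{D^{-1}}_Y\quad\text{for all admissible }Y
\end{equation}
holds with $\Lambda=N^{1/2}$. We assume it from now on with $\Lambda=N^b$ for some $b\ge0$, and we improve it.

\begin{lemma}\label{lem:vertices}
\textup{(a)} For a mixed splitting, and for a diagonal splitting $\alpha\to\beta\beta$, we have respectively
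\[
\sn{\sfV Y}^2\lesssim\Lambda\av{\bar p^2\sigma^{-\frac a{1+a}}}_Y,\qquad
\sn{\sfV Y}^2\lesssim\av{|\Omega|\one_{|\Omega|>c_0\bar p}+\Lambda\bar p^{1+1/z_\beta-a}}_Y .
\]
Both are $\lesssim\Lambda\av{|\Omega|+\Gamma^{1/(1+a)}}_Y$.

\textup{(b)} Let $Y$ be supported on $\{|\Omega|\le W\}$, where $W\ge\mu$. For a mixed merging, $\sn{\sfV Y}^2\lesssim W\|Y\|^2$. For a diagonal merging, write $\sfV=\sfV^{\rm res}+\sfV^{\rm off}$ according to whether $c_0|P|\le W$ or not. Then, for $0\le s\le2$,
\[
\sn{\sfV^{\rm off}Y}^2\lesssim\av{\sigma^{1/2}\bar p}_Y,\qquad\av{|P|^{-s}}_{\sfV^{\rm res}Y}\lesssim W^{2-s}\av{\bar p}_Y .
\]
\end{lemma}

\begin{proof}
(a) A splitting reduces $\sigma$ by at most a factor $2$. If it is mixed, the outgoing value of $\Omega$ is affine in $p$ with slope $v_\beta-v_\gamma\neq0$. So $\int D^{-1}dp\le C\sigma^{-a/(1+a)}$, and \eqref{eq:H} applies. If it is diagonal, use \eqref{eq:crude} where $|\Omega|>c_0\bar p$. Elsewhere the outgoing value of $|\Omega|$ is at least $c_0\bar p$, and
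\[
\int D^{-1}dp\le C\int(\bar p+|p|^{z_\beta})^{-1-a}dp\le C\bar p^{1/z_\beta-1-a}.
\]
The last claim holds because $z_\alpha-a\ge z_\alpha/(1+a)$.

(b) For a mixed merging with a given outgoing state, $p$ is confined to a set of measure $CW$. Hence $\|\sfV Y\|_{-1}^2\le CW\|Y\|^2$. A diagonal merging changes $\Omega$ by $(v_\alpha-v_\beta)P$, so $|\Omega|\ge c_0|P|$ on the support of $\sfV^{\rm off}Y$. The two bounds now follow from \eqref{eq:crude} and \eqref{eq:cs}.
\end{proof}

We record two consequences. First, suppose that $\mu\le W\le g\le1$, that $X$ is supported on $\{|\Omega|\le CW\}$, and that $\av{g+\Gamma}_X\lesssim\calC$. Let $A^\circ$ be the part of $A$ formed by the self vertices and the mergings $\sfV^{\rm res}$, the latter defined with $CW$ in place of $W$. By \eqref{eq:H}, $\sn{\Omega X}^2\lesssim\Lambda W^{1-a}\calC/g$. We also have $\Gamma^{1/(1+a)}\le g^{-a+\delta}(g+\Gamma)$. Since $\sn{(i\Omega+A)X}^2\lesssim\calC$, Lemma \ref{lem:vertices} gives
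\begin{equation}\label{eq:test}
\sn{A^\circ X}^2\lesssim\calE:=\Lambda\calC\big(g^{-a+\delta}+W^{1-a}/g\big).
\end{equation}
Second, if the incoming legs of a diagonal merging $\beta\beta\to\gamma$ satisfy $\bar p^{z_\beta}\lesssim W$ and $\bar p^2\lesssim W^{1+a}$, where $W\lesssim1$, then
\begin{equation}\label{eq:Wp}
W^{2-s_\gamma}\bar p\lesssim W^{1-a}.
\end{equation}
For self-coupled $\gamma$ this follows from the second condition. Otherwise it follows from the first and $z_\gamma\le1+1/z_\beta$.

\begin{lemma}\label{lem:levy}
Let $\alpha$ be not self-coupled, with $z_\alpha<2$. Suppose that every state in the support of $Y$ contains a quantum $(\alpha,p)$ with $k\le|p|<2k$. Then $\sn Y^2\lesssim\Lambda k^{-s_\alpha+\delta/2}\|Y\|^2$.
\end{lemma}

\begin{proof}
Let $\|Y\|=1$. Since $\sn Y^2\le k^{-2}$, we may assume $k\le N^{-\E}$ for a fixed small $\E>0$. Positive powers of $k$ then beat $N^{o(1)}$. By \eqref{eq:H} we may also assume that $D\le k^{z_\alpha+a/2}$ on the support of $Y$. There all momenta are at most $q:=k^{z_\alpha/2}$, and $|\Omega|+\Gamma\le k^{4/3}$ by \eqref{eq:DW}.

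Choose $\beta\ne\alpha$ with $G^\alpha_{\beta\beta}\ne0$ and $z_\alpha=1+1/z_\beta$, and put
\[
W=k,\qquad g=k^{1-\delta},\qquad\calC=g^{1-1/z_\beta}k^{-2}\le k^{-z_\alpha-\delta/2}.
\]
Then $\calE\le2\Lambda k^{-s_\alpha+\delta/2}$, so it suffices to prove $\sn Y^2\lesssim\calE$. Call a quantum \emph{hard} if it has mode $\beta$ and momentum larger than $q$ in modulus, and \emph{soft} otherwise. Let $\Pi$ project onto the states consisting of hard quanta only.

For each $p$ with $k\le|p|<2k$ we construct a kernel $\Psi_p=\Pi\Psi_p$ of momentum $p$, with components of degree at least two only, such that
\begin{equation}\label{eq:Psi}
\langle e_{\beta,p},\sfA\Psi_p\rangle=1,\qquad\av{g+\Gamma}_{\Psi_p}\lesssim\calC .
\end{equation}
If $\beta$ is not self-coupled, take a multiple of the indicator of the pairs $(p',p-p')$ with $g^{1/z_\beta}\le p'\le2g^{1/z_\beta}$. These quanta are hard, since $z_\alpha-1<z_\alpha/2$.

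If $\beta$ is self-coupled, then $z_\alpha=\frac53$. Let $X_p$ be the image of $e_{\beta,p}$ in Lemma \ref{lem:kpz}. It has only even degrees, and no degree $0$ since $p\ne0$. Moreover
\[
|\langle e_{\beta,p},\sfA\Pi X_p\rangle-1|^2\lesssim(\mu+k^2)\calC+k^2q\,\calC/g\lesssim k^{a/4}.
\]
So $\Psi_p=(1+o(1))\Pi X_p$ satisfies \eqref{eq:Psi}. In this case we also note that
\begin{equation}\label{eq:hard}
\Pi\sfA\Pi X_p=\Pi(\sfA X_p-e_{\beta,p})-\Pi\sfA(1-\Pi)X_p .
\end{equation}
The first term on the right has $\|\cdot\|_{-1}^2\lesssim\calC$. The second consists of vertices with a soft leg. By \eqref{eq:vertex} and $\bar p\le g^{-1/3}(g+\Gamma)$, it has
\begin{equation}\label{eq:softleg}
\av{\hat p^{-s_\beta}}\lesssim q^{2-s_\beta}g^{-1/3}\calC\le k^{\frac1{12}-\frac{5a}4}\calC\le\calC .
\end{equation}

Let $\calN_k$ count the quanta $(\alpha,p)$ with $k\le|p|<2k$, and put $Y_p=a_{\alpha,p}\calN_k^{-1}Y$. Then $Y=\sum_pa^*_{\alpha,p}Y_p$ and $\sum_p\|Y_p\|^2\le1$. Using $\calF=\calF_{\rm hard}\otimes\calF_{\rm soft}$, define $X=\sum_p\Psi_p\otimes Y_p$. The summands have disjoint supports. Thus $\av{g+\Gamma}_X\lesssim\calC$ and $|\Omega|\le Ck$ on the support of $X$, so \eqref{eq:test} applies. We go through the terms of $A^\circ X$.

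\emph{Self vertices.} For a mode other than $\beta$ we have $\bar p^{3/2}\le k$. These vertices contribute $\lesssim\Lambda k^{1-a}\calC/g$ to $\sn{\cdot}^2$, by \eqref{eq:H} and \eqref{eq:vertex}. For the mode $\beta$, the part with a soft leg contributes $\lesssim\Lambda\calC$, as in \eqref{eq:softleg}. The part with three hard legs is a multiple of $\sum_p(\Pi\sfA\Psi_p)\otimes Y_p$, and it contributes $\lesssim\Lambda\calC$ by \eqref{eq:hard}.

\emph{Resonant mergings that leave a hard quantum.} The outgoing state has $\sigma\ge q^2$. The largest momentum in a state of $X$ is hard, so $\bar p\le\Gamma^{1/z_\beta}$. By Lemma \ref{lem:vertices}(b) with $s=0$, these terms have
\[
\|\cdot\|_{-1}^2\lesssim k^2q^{-2}\av{\bar p}_X\le\av{k^{1-1/z_\beta}\Gamma^{1/z_\beta}}_X\lesssim\calC .
\]

\emph{Resonant mergings that leave no hard quantum.} These merge the two quanta of the degree-two part of $\Psi_p$. By \eqref{eq:Psi} their sum is $\sum_{\gamma\ne\beta}G^\gamma_{\beta\beta}\sum_pa^*_{\gamma,p}Y_p$. For $\gamma\neq\alpha$ the summand is supported on $\{|\Omega|\ge c_0k\}$. By \eqref{eq:crude} it contributes $\lesssim qk^{-2}\le k^{-z_\alpha}\le\calC$.

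The only term left is $G^\alpha_{\beta\beta}Y$. Hence $\sn Y^2\lesssim\calE$.
\end{proof}

\begin{lemma}\label{lem:self}
Let $\alpha$ be self-coupled, and let $Y$ be supported as in Lemma \ref{lem:levy}. Then $\sn Y^2\lesssim\Lambda k^{-s_\alpha+\theta}\|Y\|^2$.
\end{lemma}

\begin{proof}
Let $\|Y\|=1$ and put
\[
W=k^{\frac32-\theta},\qquad g=k^{\frac32-\delta},\qquad\calC=g^{1/3}k^{-2}=k^{-\frac32-\frac\delta3}.
\]
Then $\calE\le\Lambda k^{-s_\alpha}(k^{7\delta/6}+k^{2\delta/3-\theta})\le2\Lambda k^{-s_\alpha+\theta}$. By \eqref{eq:H} we may assume that $D\le W^{1+a}$ on the support of $Y$.

The space $\calF$ is the tensor product of the Fock spaces of the single modes. Let $X$ be obtained from $Y$ by applying Lemma \ref{lem:kpz} to the factor $\alpha$. This changes neither $\Omega$ nor the quanta of the other modes, so \eqref{eq:test} applies. The self vertices of $\alpha$ give $G^\alpha_{\alpha\alpha}Y$, up to an error with $\|\cdot\|_{-1}^2\lesssim\calC$.

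The vertices of $A^\circ$ whose incoming legs belong to other modes contribute $\lesssim\Lambda W^{1-a}\calC/g$. This follows from \eqref{eq:H} and \eqref{eq:DW}, together with \eqref{eq:vertex} for self vertices, and with Lemma \ref{lem:vertices}(b) and \eqref{eq:Wp} for mergings.

There remain the resonant mergings $\alpha\alpha\to\gamma$, for which $z_\gamma\le\frac53$. For these we have $\sn\cdot^2\lesssim\Lambda\av{|P|^{-s}}$ with $s=\frac53+a-\frac\delta2$. This holds by \eqref{eq:H} if $\gamma$ is self-coupled, and by Lemma \ref{lem:levy} and a dyadic decomposition otherwise. Since $\av{\bar p}_X\lesssim g^{-1/3}\calC=k^{-2}$, their contribution is
\[
\lesssim\Lambda W^{\frac13-a+\frac\delta2}k^{-2}\le\Lambda k^{-s_\alpha+\frac{3\delta}4-\theta}\le\Lambda k^{-s_\alpha+\theta}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:res}]
We claim that \eqref{eq:H} implies
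\begin{equation}\label{eq:gain}
\sn Y^2\lesssim\av{D^{-1}(1+\Lambda D^{\theta/2})}_Y .
\end{equation}
Decompose $Y$ according to which summand of $D$ is the largest, and according to its dyadic size. If it is $\sigma$, use $\sn Y\le\|Y\|_{-1}$. If it is some $|p_i|^{s_{\alpha_i}}$, then $z_{\alpha_i}<2$, and we use Lemma \ref{lem:levy} or \ref{lem:self}.

In the remaining case $|\Omega|\asymp W$ and $D\lesssim W^{1+a}$. Put $X=Y/\Omega$. By Lemma \ref{lem:vertices}, the vertices outside $A^\circ$ contribute $\lesssim\Lambda W^{1-a+\delta}\|X\|^2$ to $\sn{AX}^2$. For the vertices of $A^\circ$, Lemmas \ref{lem:levy} and \ref{lem:self} let us use $s=s_\gamma-\theta$, where $\gamma$ is the outgoing mode. By \eqref{eq:vertex} and \eqref{eq:Wp} they contribute $\lesssim\Lambda W^{1-a+2\theta/3}\|X\|^2$. Now \eqref{eq:nf} gives \eqref{eq:gain}.

Use \eqref{eq:gain} where $D\le\Lambda^{-1/(1+\theta/2)}$ and \eqref{eq:crude} elsewhere. This gives \eqref{eq:H} with $b$ replaced by $b/(1+\theta/2)$. Finitely many iterations make $b$ as small as we wish.
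\end{proof}

Since $a$ is arbitrarily small and all momenta are at least $1/N$, Proposition \ref{prop:res} and Lemma \ref{lem:vertices} hold with $\Lambda=1$ and $a=0$.

\subsection{Relaxation and height fluctuations}

\begin{proof}[Proof of Proposition \ref{prop:spec}]
Let $e=e_{\alpha,k}$, $\phi=\phi^\alpha_k$ and $\omega=v_\alpha k+w$. Then $\sfm_k([w-\mu,w+\mu])$ is at most $2\mu$ times the left side of \eqref{eq:transfer}. Proposition \ref{prop:res} gives $\sn e^2\lesssim|k|^{-z_\alpha}$. Together with \eqref{eq:vertex} and Lemma \ref{lem:vertices}(a), it also gives $\sn{Ae}^2\lesssim|k|^{z_\alpha}$. Hence $\sn e^2\lesssim|k|^{z_\alpha}w^{-2}$ by \eqref{eq:nf}. This proves the first bound.

For the second, put $R=(\lambda+iv_\alpha k-L)^{-1}$, $y=(L-iv_\alpha k)\phi$ and $y^*=(L^*+iv_\alpha k)\phi$. The integral in \eqref{eq:spec} is the real part of
\[
1-\lambda\langle\phi,R\phi\rangle=-\lambda^{-1}\big(\langle\phi,y\rangle+\langle y^*,Ry\rangle\big).
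\]
Lemma \ref{lem:comp} gives $|\langle\phi,y\rangle|\lesssim k^2$. Since $\av{(\lambda+\sigma_0)^{-1}}_{Ae}\le Ck^2\lambda^{-1/2}$, it also gives
\[
|\langle f,y\rangle|^2+|\langle f,y^*\rangle|^2\lesssim k^2\lambda^{-1/2}\big(\lambda\|f\|^2+\calD(f)\big).
\]
Take $f=Ry$, for which $\lambda\|f\|^2+\calD(f)\le C|\langle f,y\rangle|$. This yields $|\langle y^*,Ry\rangle|\lesssim k^2\lambda^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $z=z_\alpha$ and take $N=\lceil t^8\rceil$. The rates are bounded and local. So the processes on $\bbZ$ and on $\bbZ_N$ can be coupled to agree within distance $N/4$ of the origin up to time $t$, outside an event of probability $e^{-cN}$. We may therefore work on the ring.

The field $H(x)=h^\alpha_t(x+\lfloor v_\alpha t\rfloor)-h^\alpha_0(x)$ is stationary in $x$. Thus $\Var H(0)=N^{-1}\sum_k\Var\widehat H(k)$, where $\widehat H(k)=N^{-1/2}\sum_xe^{ikx}H(x)$. The flow through a bond is a martingale plus the time integral of a local function, so $\Var\widehat H(k)\le Ct^2$. Hence the terms with $|k|\le t^{-2}$ contribute $O(1)$. For the others use
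\[
(1-e^{ik})\widehat H(k)=e^{-ik\lfloor v_\alpha t\rfloor}\phi^\alpha_k(\eta_t)-\phi^\alpha_k(\eta_0).
\]
It follows that $1+\Var H(0)$ is comparable to
\[
1+\int_{t^{-2}<|k|\le1}k^{-2}Q(k)\,dk,\qquad Q(k)=\int(1-\cos wt)\,\sfm_k(dw).
\]

The second bound in \eqref{eq:spec} gives $\sfm_k(|w|>c_0|k|)\lesssim|k|^{1/2}$ and $Q(k)\lesssim k^2t^{3/2}$. The first bound then gives $Q(k)\lesssim\min(1,t|k|^z+|k|^{1/2})$. Use the former bound on $Q$ for $|k|\le1/t$ and the latter otherwise. We obtain $\Var H(0)\lesssim t^{1/z}+t^{1/2}\le2t^{1/z}$.

For the lower bound consider $|k|\asymp t^{-1/z-\E}$ with $\E$ small. By \eqref{eq:spec}, $\sfm_k$ gives mass $1-o(1)$ to $\{t^{-\E}|k|^z\le|w|\le1/t\}$. So $Q(k)\ge ct^{-6\E}$ and $\Var H(0)\ge ct^{1/z-5\E}$. This proves \eqref{eq:var}.

For \eqref{eq:relax} take $N=\lceil k^{-8}\rceil$. Moving $k$ to the nearest point of $\frac{2\pi}N\bbZ$ changes $\widehat S_\alpha$ by $O((1+t)^2/N)=o(1)$ for $t\le T_+$. The first limit follows from $|\widehat S_\alpha-1|^2\le2Q(k)$. The time average in the second is at most $C\sup_w\sfm_k([w,w+1/T_+])\lesssim|k|^\E+|k|^{1/2}$.
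\end{proof}

\section{Smoothing lemma}\label{sec:smooth}

In this section there is a single mode, and momenta range over all of $\frac{2\pi}N\bbZ\setminus\{0\}$. We allow any large real $N$ and any $\mu\in[N^{-1/2},1]$. The chaos expansion identifies $\calF$ with $L^2$ of the mean-zero white noise $\phi=\partial_xh$ on $\bbR/N\bbZ$. Let $\calN$ denote the degree. Consider the stationary Cole--Hopf solution $\phi_t=\partial_x\log\mathcal Z_t$ of the stochastic Burgers equation:
\begin{equation}\label{eq:sbe}
\partial_t\phi=\partial_x^2\phi+\partial_x(\phi^2)+\sqrt2\,\partial_x\dot W,\qquad
\partial_t\mathcal Z=\partial_x^2\mathcal Z+\sqrt2\,\mathcal Z\dot W .
\end{equation}
We use two known facts.

\smallskip
(F1) The process $\phi_t$ is the limit in law of its stationary Galerkin approximations, and its time reversal has the law of $-\phi_t$ \cite{GuJ,GP18,GP20}. The generators of the approximations are $-\sigma_0-\sfA$ with the legs of $\sfA$ cut off \cite[Section 2]{GP20}. Their resolvents are uniformly bounded from $L^2$ to the norm $\|\cdot\|_1$. Taking weak limits, every $f$ in the domain of the generator of $\pm\phi_t$ has $\|f\|_1<\infty$, and the generator acts on it, degree by degree, as $-\sigma_0\mp\sfA$.

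(F2) On $\bbR$, with $\mathcal Z_0=\delta_0$, the process $t^{-1/3}(\log\mathcal Z_t(t^{2/3}\,\cdot)+t/12)$ converges in law, locally uniformly, to a rescaled parabolic Airy$_2$ process \cite{AH,QS,Vi,Wu}. By the Brownian Gibbs property \cite{CH}, with positive probability the values of the limit at $1$ and $-1$ both exceed its value at $0$ by more than $2$.

\smallskip
Fix an integer $M$ with $(\log N)^2\le M\le(\log N)^C$. For each $\ell=2^{-i}N\ge1$ consider the two grids $\ell\bbZ$ and $\ell(\bbZ+\frac12)$. For a grid, let $\calG$ be the $\sigma$-algebra generated by the increments of $h$ between its points. Let $\mathcal B$ be the event that $h$ oscillates by more than $M\sqrt\ell$ on some interval of some length $\ell\ge1$. Put
\[
V=\max\big(\one_{\mathcal B},\ \max_{\text{grids}}\bbP(\mathcal B\,|\,\calG)\big).
\]
Since $\bbP(\mathcal B)\le CN^2e^{-cM^2}$, we have $\|V\|_{L^4}\le e^{-2M}$.

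The next lemma is the geometric heart of the paper. Its proof resembles the revealment method of Schramm and Steif \cite{SS}.

\begin{lemma}\label{lem:erase}
Let $\ell=2^{-i}N\ge1$ and $t=M^6\ell^{3/2}\le N^{1/2}$. For $\|f\|_1<\infty$ and $|\zeta|=1$,
\[
\av{\min(1,\ell^2\sigma_0)}_f\le C\big(\Delta+\av{\sigma_0}_f+\langle f,Vf\rangle\big),\qquad\Delta:=\bbE|f(\phi_t)-\zeta f(\phi_0)|^2 .
\]
The same holds for the process $-\phi_t$.
\end{lemma}

\begin{proof}
By density we may take $f$ to be a cylinder polynomial. Put $r=M^4\ell=t^{2/3}$. Fix a grid of mesh $\ell$ and call its cells \emph{blocks}. Let $\mathcal Z(x,y)$ be the fundamental solution on $\bbR$ from $(0,x)$ to $(t,y)$, with $N$-periodic noise. Then $h_t(y)=\log\int\mathcal Z(x,y)e^{h(x)}dx$.

\emph{Step 1: a block is dominated with positive probability.} For a block $B=[b,b+\ell]$ and a slope $\vartheta\in\bbR$, we claim that with probability at least $c>0$,
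\begin{equation}\label{eq:dom}
\int_B\mathcal Z(x,y)e^{\vartheta x}dx\le e^{-\sqrt r}\int_{(B-r)\cup(B+r)}\mathcal Z(x,y)e^{\vartheta x}dx\qquad\text{for all }y\in\bbR .
\end{equation}
By shear invariance of the noise, $\mathcal Z(x,y)e^{\vartheta x}$ has the law of $\mathcal Z(x,y+2\vartheta t)$ times a deterministic function of $y$. So we may take $\vartheta=0$. Write $\mathcal Z_B(y)=\int_B\mathcal Z(x,y)dx$.

For $x<x'$ and $y<y'$ we have $\mathcal Z(x,y)\mathcal Z(x',y')\ge\mathcal Z(x,y')\mathcal Z(x',y)$. This follows from \cite{KM} for mollified noise, and passes to the limit. Hence $\mathcal Z_B/\mathcal Z_{B+r}$ is non-increasing in $y$, and $\mathcal Z_B/\mathcal Z_{B-r}$ is non-decreasing. So \eqref{eq:dom} holds once both ratios are at most $e^{-\sqrt r}$ at the single point $y=b$.

For non-periodic noise this has probability bounded below, by (F2), because $\sqrt r=t^{1/3}\to\infty$ and $\ell/r\to0$. Couple the two noises to agree on $[b-N/2,b+N/2]$. In both models the paths that leave this interval contribute at most $Ce^{-cN}$ in mean. In the non-periodic model the three integrals exceed $e^{-t}$ with high probability. This proves the claim.

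\emph{Step 2: resampling.} Given $\calG$, the function $h$ is its linear interpolation plus independent Brownian bridges $\beta_B$ on the blocks. Let $\phi'$ be built from the same interpolation and new bridges $\beta'_B$. Call $B$ a \emph{valley} if $h(b-r)+h(b+r)\ge2h(b)$. Let $\mathcal I$ be the set of valleys that satisfy \eqref{eq:dom} with $\vartheta=(h(b+r)-h(b-r))/2r$. This set is determined by $\calG$ and the noise.

For $0\le u\le\pi/2$ let $h^u$ have the bridges $\beta_B\cos u+\beta'_B\sin u$ for $B\in\mathcal I$, and $\beta_B$ otherwise. Each $\phi^u=\partial_xh^u$ is a white noise independent of $\dot W$. Evolve all of them with the same $\dot W$.

Let $\mathcal O$ be the event that both $h$ and $h'$ oscillate by at most $M\sqrt\ell$ on every block. On $\mathcal O$, the function $h^u(x)-\vartheta x$ oscillates by at most $CM\sqrt\ell$ on each block. For a valley, its values at $b\pm r$ are at least its value at $b$. So \eqref{eq:dom} and periodicity show that, for $B\in\mathcal I$ and all $y$,
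\[
\frac{\int_{B+N\bbZ}\mathcal Z(x,y)e^{h^u(x)}dx}{\int_\bbR\mathcal Z(x,y)e^{h^u(x)}dx}\le e^{-\sqrt r+CM\sqrt\ell}\le e^{-M}.
\]
Therefore $|\partial_uh^u_t(y)|\le1/N$ on $\mathcal O$. Since $\bbE\int|\delta f/\delta h(y)|^2dy=\av{\sigma_0}_f$, the chain rule gives $\bbE[\one_{\mathcal O}|f(\phi^0_t)-f(\phi^{\pi/2}_t)|^2]\le\av{\sigma_0}_f$. By the triangle inequality,
\begin{equation}\label{eq:resample}
\bbE\big[\one_{\mathcal O}|f(\phi^0)-f(\phi^{\pi/2})|^2\big]\le6\Delta+3\av{\sigma_0}_f .
\end{equation}

Given $\calG$ and $\mathcal O$, the bridges $\beta_B$ are still independent, the $\beta'_B$ are an independent copy, and both are independent of $\mathcal I$. Let $f=\sum_Sf_S$ be the Hoeffding decomposition for this conditional law, indexed by sets of blocks. The left side of \eqref{eq:resample} equals
\[
2\,\bbE\Big[\bbP(\mathcal O\,|\,\calG)\sum_S\bbP(S\cap\mathcal I\ne\emptyset\,|\,\calG)\,\|f_S\|^2\Big].
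\]
By Step 1, $\bbP(S\cap\mathcal I\neq\emptyset\,|\,\calG)\ge c$ whenever $S$ contains a valley.

Repeat the argument for the time-reversed process. By (F1) this amounts to replacing $h$ by $-h$, with the same $\Delta$. Every block is a valley for $h$ or for $-h$, so the two estimates together cover every non-empty $S$. Hence $\bbE[\one_{\mathcal O}|f(\phi)-f(\phi')|^2]\le C(\Delta+\av{\sigma_0}_f)$. The complement of $\mathcal O$ contributes at most $8\langle f,Vf\rangle$. Thus $\|f-\bbE(f|\calG)\|^2$ satisfies the asserted bound, for each of the two grids.

\emph{Step 3: from blocks to momenta.} Let $\pi,\pi'$ be the projections onto the functions constant on the blocks of the two grids. In degree $n$ the two conditional expectations are $\pi^{\otimes n}$ and $\pi'^{\otimes n}$. For any two orthogonal projections $\mathsf P,\mathsf P'$, the quantity $\|f\|^2-\|\mathsf P\mathsf P'f\|^2$ is within a factor $3$ of $\|f-\mathsf Pf\|^2+\|f-\mathsf P'f\|^2$.

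Two points at distance at most $\ell/2$ share a block of one of the grids. So, for a function $\psi$ of one variable,
\[
\|\psi\|^2-\|\pi\pi'\psi\|^2\ge\frac c\ell\iint_{|x-y|\le\ell/2}|\psi(x)-\psi(y)|^2dx\,dy\ge c'\av{\min(1,\ell^2p^2)}_\psi .
\]
That is, $0\le\pi'\pi\pi'\le1-c'\min(1,\ell^2p^2)$. Taking tensor powers gives $1-(\pi'\pi\pi')^{\otimes n}\ge c''\min(1,\ell^2\sigma_0)$, which finishes the proof.
\end{proof}

We also need to know how $\sfA$ grows with the degree. For symmetric $f$ of degree $n+1$ and $f'$ of degree $n$,
\begin{equation}\label{eq:trace}
|\langle f,\sfA f'\rangle|\le Cn^{3/4}\,\|f\|^{1/2}\av{\sigma_0}_f^{1/4}\av{\sigma_0}_{f'}^{1/2}.
\end{equation}
Indeed, $|\int f(p,P-p,\cdot)dp|^2\le Cu^{-1}\int(p^2+u^2)|f|^2dp$ for every $u>0$. Integrate over the other variables and optimize in $u$. Then use \eqref{eq:A} and the fact that $\av{p_1^2}=\av{\sigma_0}/\text{degree}$ for symmetric kernels. What matters is that $3/4<1$, as in the graded sector condition of \cite{SVY}.

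Let $0\le g\le1$, and let the sign $\varsigma$ of the nonlinearity in \eqref{eq:sbe} flip at rate $g/2$. The pair $(\phi,\varsigma)$ is a stationary Markov process. Writing functions as $f=U+\varsigma X$, its generator is
\[
\bfL f=(-\sigma_0U+\sfA X)+\varsigma\big(-(g+\sigma_0)X+\sfA U\big).
\]
With $\bar g=g+\mu$ put
\[
D_0=\sigma+\min(\sigma_0^{3/4},\bar g^{-1/3}\sigma_0),\qquad D_1=\bar g+\sigma_0+\sigma_0^{3/4}.
\]
Let $\|f\|_*^2=\av{D_0}_U+\av{D_1}_X$, and let $\|\cdot\|_{-*}$ be the dual norm.

At a vertex, the values $s$ and $s'$ of $\sigma_0$ on the states of higher and lower degree satisfy $s'\le2s$. For $s'\le8s$ one checks that $s's^{1/2}\le C\min(D_0(s')D_1(s),D_1(s')D_0(s))$. Decompose the range $\sigma_0\le1$ dyadically. Then \eqref{eq:trace} gives, for $f,f'$ of degrees $n+1$ and $n$,
\begin{equation}\label{eq:graded}
|\langle f,\varsigma\sfA f'\rangle|\le Cn^{3/4}(\log N)\|f\|_*\|f'\|_* .
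\end{equation}
In particular, if $\|f\|_1<\infty$ then $\liminf_n|\re\langle\one_{\calN\le n}f,\varsigma\sfA f\rangle|=0$. So a solution of $(\mu+i\omega+V-\bfL)f=Y$ with $\|f\|_1<\infty$ is unique, and for $Y\in L^2$ it satisfies
\begin{equation}\label{eq:energy}
\|f\|_1^2+g\|X\|^2+\langle f,Vf\rangle=\re\langle f,Y\rangle .
\end{equation}
The flips and $V$ are bounded perturbations. So, by (F1), this applies to the resolvent $\bfR_\omega=(\mu+i\omega+V-\bfL)^{-1}$ of the process killed at rate $V$, and likewise to its adjoint.

\begin{proposition}\label{prop:smooth}
For large $N$ we have $\|\bfR_0Y\|_*\le M^{10}\|Y\|_{-*}$.
\end{proposition}

\begin{proof}
We first bound the real part at every frequency $\omega\in\bbR$. Put $H=\re\bfR_\omega$, $f=HY=U+\varsigma X$ and $\rho=\langle Y,HY\rangle$. By \eqref{eq:energy} and convexity,
\[
\|f\|_1^2+g\|X\|^2+\langle f,Vf\rangle\le\rho .
\]

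Let $T=e^{-t(\mu+i\omega+V-\bfL)}$. By Bochner's theorem, $\langle Y,e^{t(\bfL-V)}Y\rangle$ is the Fourier transform of a positive measure $\sfm_Y$. For $\re\lambda>0$, the partial fraction expansion of $\coth$ gives $\re\lambda^{-1}\le t\re(1-e^{-t\lambda})^{-1}$. Therefore
\[
H\le t\re\big[(1-T)^{-1}\big]\le t\,[\re(1-T)]^{-1},\qquad\text{so}\qquad\re\langle f,(1-T)f\rangle\le t\rho .
\]
Let $f_t$ denote $f$ evaluated along the stationary process, and let $\chi=\exp(-\mu t-\int_0^tV)$. By the Feynman--Kac formula,
\[
2\re\langle f,(1-T)f\rangle=\bbE\big[\chi|f_t-e^{i\omega t}f_0|^2+(1-\chi)(|f_t|^2+|f_0|^2)\big]\ge\tfrac12\bbE|f_t-e^{i\omega t}f_0|^2 .
\]

If $t\le1/\bar g$, then with probability at least $e^{-1/2}$ there is no flip before time $t$. So Lemma \ref{lem:erase} gives
\[
\ell^{-3/2}\av{\min(1,\ell^2\sigma_0)}_f\le CM^6\rho\qquad\text{for }1\le\ell=2^{-i}N\le M^{-4}\bar g^{-2/3}.
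\]
Summing over $\ell$ and adding $\av{\sigma_0}_f\le\rho$, we get $\av{D_0}_f\le CM^8(\log N)\rho$. Since $D_1\le C(g+D_0)$, this yields $\|f\|_*^2\le M^9\rho$. As $\rho=\langle Y,f\rangle$, we conclude that
\begin{equation}\label{eq:real}
\re\langle Y,\bfR_\omega Y\rangle\le M^9\|Y\|_{-*}^2\qquad\text{for all }\omega\in\bbR .
\end{equation}

It remains to bound $\langle Y',\bfR_0Y\rangle$. On $\{\sigma_0>1\}$ the norms $\|\cdot\|_{-*}$ and $\|\cdot\|_{-1}$ are comparable. So if $Y$ or $Y'$ is supported there, \eqref{eq:energy} and \eqref{eq:real} suffice. If $Y$ is supported on $\{\sigma_0\le1\}$, then $\sfm_Y$ has total mass at most $C\|Y\|_{-*}^2$. By \eqref{eq:real} it gives mass at most $2\mu M^9\|Y\|^2_{-*}$ to each interval of length $2\mu$. Hence
\[
|\langle Y,\bfR_0Y\rangle|\le\int|\mu-iw|^{-1}\sfm_Y(dw)\le CM^9(\log N)\|Y\|_{-*}^2 .
\]
Polarization completes the proof.
\end{proof}

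We now remove the killing and show that high degrees are negligible.

\begin{proposition}\label{prop:degree}
Let $Z$ have degree at most $M$ and $\|Z\|=1$. Then $f=(\mu-\bfL)^{-1}Z$ satisfies
\[
\|f\|_*\le M^{10}\|Z\|_{-*}+N^{-8},\qquad\|\one_{\calN\ge M^{49}}f\|_*\le N^{-8}.
\]
\end{proposition}

\begin{proof}
Markov semigroups contract $L^4$, so hypercontractivity gives $\|f\|_{L^4}\le2\mu^{-1}3^{M/2}$. Put $j=\lceil10\log N\rceil$, $\vartheta=M^{-48}$ and
\[
w(n)=e^{-j}+(1-e^{-\vartheta n})^j,\qquad w=w(\calN).
\]
Since $e^{-\vartheta\calN}$ is a Markov operator, $\|wf\|_{L^4}\le2^{j+1}\|f\|_{L^4}$. As $\|V\|_{L^4}\le e^{-2M}$, both $\|Vf\|_{-*}$ and $\|Vwf\|_{-*}$ are at most $N^{-10}$. The first claim now follows from $f=\bfR_0(Z+Vf)$.

We have $(1-e^{-\vartheta n})^{j-1}\le w(n)^{1-1/j}\le e\,w(n)$. Hence $0\le w(n+1)-w(n)\le Cj\vartheta e^{-\vartheta n}w(n)$. Since $n^{3/4}\vartheta e^{-\vartheta n}\le\vartheta^{1/4}$, \eqref{eq:graded} gives
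\[
\|\varsigma[w,\sfA]f\|_{-*}\le C(\log N)^2\vartheta^{1/4}\|wf\|_*\le\tfrac12M^{-10}\|wf\|_* .
\]
By uniqueness, $wf=\bfR_0(wZ+\varsigma[w,\sfA]f+Vwf)$, with $\bfR_0$ extended by continuity. Also $\|wZ\|_{-*}\le2e^{-j}\mu^{-1/2}$. Proposition \ref{prop:smooth} therefore gives $\|wf\|_*\le N^{-9}$. Finally, $w(n)\ge\frac12$ for $n\ge M^{49}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:kpz}]
Take $M$ larger than the degree of $Z$, and write $(\mu-\bfL)^{-1}Z=U-\varsigma X'$. Then $\sfA X'-Z=-\sigma U$. On the support of $Z$ we have $D_0\ge cg^{-1/3}k^2$. Hence, by Proposition \ref{prop:degree},
\[
\|\sigma U\|_{-1}^2+\av{D_1}_{X'}\lesssim g^{1/3}k^{-2}\|Z\|^2 .
\]
Let $X$ be the restriction of $X'$ to degrees at most $M^{49}+1$ and to momenta in $\calP$. On these states $g+\Gamma\lesssim D_1$.

The cut in degree creates a negligible error, by Proposition \ref{prop:degree} and \eqref{eq:graded}. The cut in momentum affects only vertices at which the state of higher degree has $\sigma_0\ge\frac12$. By \eqref{eq:trace} it creates an error $\lesssim\|X'\|_1$ in the norm $\|\cdot\|_{-1}$. The last statement of the lemma follows from the invariance of $\bfL$ under translations and under $(\phi,\varsigma)\mapsto(-\phi,-\varsigma)$.
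\end{proof}

\section{Exact statistics}\label{sec:exact}

In this section all modes are self-coupled. Put $K=t^\varkappa$, $L_K=L+K\mathcal S$ and $N=\lceil t^2\rceil$, so that $\mu\asymp1/t$. We now let $\sigma=\mu+K\sigma_0$ in the definitions of $\|\cdot\|_{\pm1}$, $\sn\cdot$, $\Gamma$ and $D$, and we replace $\calD$ by $K\calD$ in $\|f\|_1$.

Proposition \ref{prop:transfer} is unaffected, since the right side of \eqref{eq:comp} only increases. The substitution $p\mapsto K^2p$ multiplies $K\sigma_0$, $\sfA$ and $|p|^{3/2}$ by the same factor $K^3$. It leads to the setting of Section \ref{sec:smooth}, with length $N/K^2$ and mass $K^3\mu$. So Lemma \ref{lem:kpz} holds provided $g\le K^{-3}$.

Lemma \ref{lem:levy} is now vacuous. In Lemma \ref{lem:self} we have $Kk^2\le W^{1+a}\le k^{3/2+a}$, which implies $g\le K^{-3}$. The bound \eqref{eq:crude} is proved as before where $\sigma\le1$, and follows from $\sn Y\le\|Y\|_{-1}$ elsewhere. The rest of Section \ref{sec:res} used only that $\sigma\ge\mu+\sigma_0$, that $\sigma$ is additive over quanta up to the constant $\mu$, and that a splitting reduces it by at most a factor $2$. Thus Proposition \ref{prop:res} and Lemma \ref{lem:vertices} hold, with $\Lambda=1$ and $a=0$.

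Fix $\alpha$ and write $G=G^\alpha_{\alpha\alpha}$. Let $\mathcal L=-K\sigma_0+G\sfA$ be the generator of
\begin{equation}\label{eq:sbeK}
\partial_s\phi=K\partial_x^2\phi-G\partial_x(\phi^2)+\sqrt{2K}\,\partial_x\dot W\qquad\text{on }\bbR/N\bbZ .
\end{equation}

\begin{lemma}\label{lem:decouple}
Let $Y,Y'$ be unit kernels of bounded degree and total momentum $k$, all of whose quanta have mode $\alpha$ and momentum $O(t^{-2/3})$. Let $\lambda t>0$ be fixed. Then
\[
\big|\langle IY',(\lambda+iv_\alpha k-L_K)^{-1}IY\rangle-\langle Y',(\lambda-\mathcal L)^{-1}Y\rangle\big|\lesssim tK^{-1/6}.
\]
\end{lemma}

\begin{proof}
Put $\omega=v_\alpha k$ and $f=(\lambda-i\omega-L_K^*)^{-1}IY'$. Then $f/(C\sqrt t)$ satisfies the assumptions of Proposition \ref{prop:transfer}. Its extension therefore obeys
\[
\|F\|\le Ct,\qquad\av{\sigma_0}_F\lesssim t/K,\qquad|\langle F,\cdot\,\rangle|\lesssim\sqrt t\,\sn{\cdot}.
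\]
Let $X'=(\lambda-\mathcal L)^{-1}Y$. Rescale and apply Proposition \ref{prop:degree} with $g=0$. This shows that $\av{\sigma+\sigma_0^{3/4}}_{X'}\lesssim t$, and that $X'$ is negligible beyond an admissible degree. Let $X$ be its restriction to these degrees and to $\{\sigma_0\le K^{-2}\}$. Note that $\Omega X=0$.

Write $\approx$ for equality up to an error $\lesssim tK^{-1/2}$, and let $B$ be the part of $A$ without self vertices. We claim that
\begin{align*}
\langle Y',X'\rangle\approx\langle IY',IX\rangle&=\langle f,(\lambda+i\omega-L_K)IX\rangle\approx\langle F,(\lambda+K\sigma_0-A)X\rangle\\
&\approx\langle F,Y\rangle-\langle F,BX\rangle\approx\langle f,IY\rangle-\langle F,BX\rangle .
\end{align*}
The first and last steps, and the term $\lambda$ in the second, follow from \eqref{eq:contact} with $q=1/K$. The terms $L^s$ and $L^a-i\omega$ give errors $\lesssim t/K$, by Lemma \ref{lem:comp} with mass $1/N$. Away from contacts, $-\langle IF,\mathcal SIX\rangle$ is the lattice Dirichlet form of $F$ and $X$. So, by \eqref{eq:contact}, it differs from $\langle F,\sigma_0X\rangle$ by $\lesssim K^{-1/2}\cdot t/K$. In the third step, the cutoff on $\sigma_0$ affects only vertices at which the state of higher degree has $\sigma_0\ge K^{-2}/2$. By \eqref{eq:trace} it costs $\lesssim K^{1/2}\cdot t/K$. This proves the claim.

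Finally, Lemma \ref{lem:vertices} with $W=\mu$ and Proposition \ref{prop:res} give
\[
\sn{BX}^2\lesssim\av{\sigma_0+\sigma_0^{5/6}+\sigma^{1/2}\sigma_0^{1/2}}_X\lesssim K^{-1/3}\av{\sigma+\sigma_0^{3/4}}_X\lesssim tK^{-1/3}.
\]
Hence $|\langle F,BX\rangle|\lesssim tK^{-1/6}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fp}]
After rescaling, \eqref{eq:sbeK} at time $tT$ is \eqref{eq:sbe} at a time of order $t/K^3\to\infty$. On $\bbR$, the \textsc{kpz} equation with Brownian data converges to the \textsc{kpz} fixed point, jointly with its initial data \cite{QS,Vi,Wu}. The initial data and the noises on $\bbR$ and on $\bbR/N\bbZ$ can be coupled to agree on $|x|\le t^{3/2}$ with high probability. The paths that leave this window are negligible, as in Step 1 of Lemma \ref{lem:erase}. So the rescaled two-time law of \eqref{eq:sbeK} converges to that of $(\calY_0,\calY_T)$. Since $Kt\ll N$, we may also run the particle system on the ring.

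By density in $L^2(\bbR)$ it suffices to consider test functions $\varphi_i$ whose Fourier transforms lie in $C_c^\infty(\bbR\setminus\{0\})$. Let $Y$ be a linear combination of tensor products of the functions $t^{-1/3}\varphi_i(t^{-2/3}\cdot)$. By the law of large numbers, $IY$ differs by $o(1)$ in $L^2$ from the corresponding Hermite polynomial in the $\calY^t_0(\varphi_i)$.

Consider the autocorrelation of $IY$ in the moving frame, as a function of $T$. It is the Fourier transform of a positive measure. Summing Lemma \ref{lem:decouple} over $k$ shows that its Laplace transform has the same limit as the one for \eqref{eq:sbeK}. The total masses also have the same limit. So the measures converge weakly, and the autocorrelation converges for every $T$. By polarization, all joint moments of $(\calY^t_0,\calY^t_T)$ converge to those of $(\calY_0,\calY_T)$. These moments determine the limit law, because its marginals are Gaussian.
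\end{proof}

\appendix
\section{}\label{sec:app}

\begin{proof}[Proof of Lemma \ref{lem:ext}]
The quantity $\av{\sigma_0}_F$ is comparable to $\sum_i\sum_{\mathbf x}|F(\mathbf x+e_i)-F(\mathbf x)|^2$. A nearest-neighbor exchange moves at most two variables, each by one step. This gives the first statement.

For the converse, fix the labels $b_1,\dots,b_n$ and regard $f$ as a function on the set $\mathcal A$ of allowed $\mathbf x$. Let $R=10n^2$; we use the lemma only when $R\le N$. Let $\mathbf U$ be uniform on $\{1,\dots,R\}^n$. We first show that, for $\mathbf u\in[-2R,2R]^n$,
\begin{equation}\label{eq:path}
\sum_{\mathbf x,\,\mathbf x+\mathbf u\in\mathcal A}|f(\mathbf x+\mathbf u)-f(\mathbf x)|^2\le Cn^C\calD(f).
\end{equation}
With probability at least $\frac12$, the coordinates of $\mathbf x+\mathbf U$ are distinct and avoid all coordinates of $\mathbf x$ and $\mathbf x+\mathbf u$. In that case we can go from $\mathbf x$ to $\mathbf x+\mathbf U$, and on to $\mathbf x+\mathbf u$, one coordinate at a time without leaving $\mathcal A$. Each of these $2n$ moves is an exchange at distance at most $3R$. For fixed $\mathbf U$, the sum over $\mathbf x$ of its squared increment is at most $CR^2\calD(f)$. The Cauchy--Schwarz inequality gives \eqref{eq:path}.

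Now put $F=f$ on $\mathcal A$, and $F(\mathbf x)=\bbE[f(\mathbf x+\mathbf U)\,|\,\mathbf x+\mathbf U\in\mathcal A]$ off $\mathcal A$. This kernel is symmetric, and the conditioning event has probability at least $\frac12$. Jensen's inequality gives $\|F\|\le C\|f\|$. Combined with \eqref{eq:path}, it gives the bound on the gradients of $F$.
\end{proof}

Finally, we show that every case of \eqref{eq:z} occurs.

\begin{proposition}
Given distinct $v_1,\dots,v_d$ and arbitrary real numbers $G^\alpha_{\beta\beta}$, there is a process with $J=1$ and $m=3$ that satisfies our assumptions and has these coefficients in \eqref{eq:flux}.
\end{proposition}

\begin{proof}
Take $d+1$ species, a product measure $\nu$ of full support, and an orthonormal basis $\xi^\alpha$. Every polynomial $Q(u)$ of degree at most $3$ is the $\nu_u$-mean of a symmetric function $c(\eta(0),\eta(1),\eta(2))$. Adding a constant makes $c$ positive. Put $c_{1,1}=1$, $c_{1,2}=0$ and $c_{1,3}=c$. Then $c(\eta^{1;0,3})=c(\tau_1\eta)$, so all homogeneous product measures are invariant. The flux is
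\[
\sfj^\alpha(u)=3\Cov_{\nu_u}(c,\xi^\alpha)=\sum_\beta\Cov_{\nu_u}(\xi^\alpha,\xi^\beta)\,\partial_\beta Q(u).
\]
Take $Q=\frac12\sum_\alpha v_\alpha u_\alpha^2+\sum_{\alpha,\beta}q_{\alpha\beta}u_\alpha u_\beta^2$. The linear part of $\sfj^\alpha$ is $v_\alpha u_\alpha$. Its coefficient of $u_\beta^2$ is $(1+2\cdot\one_{\alpha=\beta})q_{\alpha\beta}$ plus a number that does not depend on the $q$'s. It can therefore be prescribed.
\end{proof}

\end{document}
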